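\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Mod}{mod}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spe}{sp}

\begin{document}

\title[Quasisymmetric classification of Cantor circle Julia sets]{QUASISYMMETRIC CLASSIFICATION OF CANTOR CIRCLE JULIA SETS WITHOUT THE DYNAMICS}
\author{Claude}
\date{Autonomous unpublished manuscript}

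\begin{abstract}
We ask when two Cantor circle Julia sets are quasisymmetrically equivalent by a map which need not respect the dynamics. From the covering degrees of the rational map we compute a polynomial and a ring, and we prove that both are quasisymmetric invariants, for hyperbolic and parabolic maps alike. For hyperbolic maps we determine exactly when these invariants are complete. Under an algebraic condition, which holds for almost all degrees, they determine the quasisymmetric class. Otherwise they are shared by infinitely many classes. The same dichotomy holds for the Lipschitz classification of dust-like self-similar sets with arbitrary ratios.
\end{abstract}

\subjclass[2020]{Primary 37F10; Secondary 30L10, 28A80}
\keywords{Julia sets; Cantor circles; quasisymmetric equivalence; Lipschitz equivalence}
\maketitle

\section{Introduction}

A homeomorphism $h$ between two metric spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
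\[
|x-a|\le t\,|x-b|\quad\Longrightarrow\quad |h(x)-h(a)|\le\eta(t)\,|h(x)-h(b)|.
\]
For subsets of the sphere we do not require $h$ to extend to the sphere. Several kinds of connected Julia sets are known to be rigid under such maps: see \cite{BLM} for Sierpi\'nski carpets and \cite{GYZ} for postcritically finite McMullen maps. This paper concerns the \emph{Cantor circles}, that is, the sets homeomorphic to the product of a Cantor set and a circle. McMullen \cite{McM} found the first Julia sets of this kind, and Ha\"issinsky and Pilgrim \cite{HP} showed that they are not all quasisymmetrically equivalent.

We call a rational map $f$ a \emph{Cantor circle map} if its Julia set $J(f)$ is a Cantor circle. Such a map has two simply connected Fatou components, whose complement is a closed annulus $A$. The set $f^{-1}(A)$ consists of $n\ge2$ disjoint essential subannuli $A_1,\dots,A_n$, and each $f:A_i\to A$ is a covering. Its degree $d_i$ is called a \emph{degree} of $f$, and $\sum 1/d_i<1$. The map $f$ is hyperbolic or parabolic, and it has one of three hyperbolic or four parabolic \emph{types}, according to its dynamics on the two simply connected components. These facts and the next theorem are due to Qiu, Yang and Yin.

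\begin{thm}[\cite{QYY15,QYY16,QY}]\label{known}
$(1)$ Any $n\ge2$ positive integers with $\sum1/d_i<1$ are the degrees of a hyperbolic Cantor circle map.

$(2)$ Cantor circle maps with the same type and the same ordered degrees are quasiconformally conjugate on their Julia sets.

$(3)$ If $f$ is hyperbolic, then $J(f)$ is quasisymmetrically equivalent to $\{z:\log|z|\in C\}$, where $C\subset\R$ is the attractor of $n$ affine contractions with ratios $1/d_i$ and disjoint images.
\end{thm}

Part (2) is the dynamical classification of \cite{QYY16}. That paper leaves open what happens when the dynamics is ignored; see also \cite{QYY18} for McMullen maps. As far as we know, the only invariants used so far are the presence of cusps and, for hyperbolic maps, the conformal dimension $1+\alpha$, where $\sum d_i^{-\alpha}=1$ \cite{HP,QY}.

We first reduce the question to Cantor sets. For a word $w=i_1\cdots i_k$ put $d_w=d_{i_1}\cdots d_{i_k}$. Let $E_f$ be the space $\{1,\dots,n\}^{\N}$ in which two sequences with longest common prefix $w$ are at distance $1/d_w$. We write $E\sim E'$ for bi-Lipschitz equivalence.

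\begin{thm}\label{reduction}
Let $f$ and $g$ be Cantor circle maps. If $J(f)$ and $J(g)$ are quasisymmetrically equivalent, then $E_f\sim E_g$. The converse holds if $f$ and $g$ are hyperbolic.
\end{thm}

To define the invariants, take a variable $x_r$ for each prime $r$, and attach to $d=\prod r^{k_r}$ the monomial $[d]=\prod x_r^{k_r}$. Put
\[
p_f=[d_1]+\dots+[d_n]\in\Z[x]=\Z[x_2,x_3,x_5,\dots].
\]
Let $\pi_f$ be the irreducible factor of $1-p_f$, with constant term $1$, which vanishes at the point $x_r=r^{-\alpha}$. Let
\[
R_f=\text{the subring of }\Z[x]/(\pi_f)\text{ generated by }[d_1],\dots,[d_n].
\]
Let $Q$ be the monoid of those monomials which lie in $R_f$ and have a power that is a product of the $[d_i]$. Let $I$ be the kernel of $\Z[Q]\to R_f$. Let $X$ be the set of ring homomorphisms $\chi:\Z[Q]\to\R$ which vanish on $I$ and are nonnegative on $Q$. We say that $f$ is of \emph{Cartier type} if $I$ is locally principal along $X$, that is, if for every $\chi\in X$ the real vector space
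\[
I_\chi=I\otimes_{\Z[Q],\chi}\R
\]
has dimension one. This property depends only on $\pi_f$ and $R_f$. Our main result is the following.

\begin{thm}\label{main}
Let $f$ and $g$ be Cantor circle maps.

$(1)$ If $J(f)$ and $J(g)$ are quasisymmetrically equivalent, then $\pi_f=\pi_g$ and $R_f=R_g$.

$(2)$ If $f$ and $g$ are hyperbolic and $f$ is of Cartier type, then $J(f)$ and $J(g)$ are quasisymmetrically equivalent if and only if $\pi_f=\pi_g$ and $R_f=R_g$.

$(3)$ If $f$ is not of Cartier type, then there are infinitely many hyperbolic Cantor circle maps with invariants $\pi_f$ and $R_f$ whose Julia sets are pairwise quasisymmetrically inequivalent.
\end{thm}

Thus the hypothesis in (2) cannot be weakened. It is usually easy to check.

\begin{prop}\label{criteria}
The map $f$ is of Cartier type in each of the following cases:

$(1)$ every monomial of $\pi_f$ lies in $Q$, for instance if $1-p_f$ is irreducible;

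$(2)$ all the degrees are powers of one integer;

$(3)$ some prime divides exactly one of the distinct values of the degrees.

\noindent A map with degrees $(3,6,6,12,16)$ is not of Cartier type.
\end{prop}

For fixed $n$, condition (3) holds for a set of degree vectors of density one. Table \ref{examples} lists some pairs with equal conformal dimensions. The Cantor sets of its second row appear in \cite{Gas}.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.15}
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
Degrees of $f$ & Degrees of $g$ & Polynomials & Rings & Equivalent\\ \hline\hline
$(4,4)$ & $(9,9,9)$ & different & --- & no\\ \hline
$(2,4)$ & $(8,8,8,8,64)$ & $1-x_2-x_2^2$ & different & no\\ \hline
$(2,32)$ & $(4,8)$ & $1-x_2^2-x_2^3$ & equal & yes\\ \hline
$(2,3)$ & $(2,18,18,18,24,81)$ & $1-x_2-x_3$ & equal & yes\\ \hline
\end{tabular}
\vskip0.2cm
\caption{Pairs of hyperbolic Cantor circle maps.}\label{examples}
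\end{table}

The space $E_f$ is bi-Lipschitz equivalent to any dust-like self-similar set with ratios $1/d_i$. The classification of such sets is an old problem, surveyed in \cite{RRW13}. Falconer and Marsh \cite{FM} found the first algebraic invariants. Complete answers are known for two maps, and for equally many multiplicatively independent ratios \cite{RRW12}, for coplanar ratios \cite{RZ}, and for commensurable ratios \cite{XX}. The last result, due to Xi and Xiong, is the one closest to ours: it is the case of one variable, and its invariant is also a ring. There is also a general criterion by graph-directed systems \cite{XR,Xi}, which is not known to be effective. Our proofs allow arbitrary real ratios. In the notation of \S\ref{sec-inv} they give the following.

\begin{thm}\label{selfsimilar}
Let $p$ and $q$ be rules. If $E_p\sim E_q$, then $\pi_p=\pi_q$ and $R_p=R_q$. If $p$ is of Cartier type, the converse holds. If it is not, then the invariants $\pi_p$ and $R_p$ are shared by infinitely many bi-Lipschitz classes.
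\end{thm}

For parabolic maps there is a further invariant. A \emph{parabolic degree} of $f$ is the degree of the first return map of a parabolic periodic Fatou component.

\begin{thm}\label{parabolic}
Let $f$ and $g$ be Cantor circle maps with quasisymmetrically equivalent Julia sets. Then every parabolic degree of $f$ is a rational power of a parabolic degree of $g$.
\end{thm}

In particular, a map with two parabolic fixed components of multiplicatively independent degrees is inequivalent to every map of the other six types. On the other hand, a map with a parabolic cycle of period two has the same Julia set as its second iterate. So the question in \cite{QYY16} on different parabolic families has an answer which depends on the degrees.

\begin{cor}\label{two}
$(1)$ Cantor circle Julia sets of $z^k+\lambda/z^l$ and $z^{k'}+\lambda'/z^{l'}$ are quasisymmetrically equivalent if and only if $\{k,l\}=\{k',l'\}$, or these two sets are $\{a,a^5\}$ and $\{a^2,a^3\}$ for an integer $a\ge2$.

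$(2)$ Let $f$ and $g$ be parabolic Cantor circle maps with $n=2$, and suppose that the degrees of $f$ are multiplicatively independent. Then $J(f)$ and $J(g)$ are quasisymmetrically equivalent if and only if $f$ and $g$ are quasiconformally conjugate on them.
\end{cor}

These results stop short of a full classification in two respects. Outside the Cartier type we find a finer invariant (Proposition \ref{invariance}), but we do not claim that it is complete. For parabolic maps, apart from Corollary \ref{two}(2), we prove only necessary conditions.

The paper is arranged as follows. In \S\ref{sec-mod} we prove Theorem \ref{reduction} by estimating moduli. In \S\ref{sec-inv} we establish the invariants. In \S\ref{sec-cartier}, the main part, we construct bi-Lipschitz maps for the Cartier type. In \S\ref{sec-non} we treat the remaining case and prove Theorems \ref{main} and \ref{selfsimilar}. In \S\ref{sec-para} we prove Theorem \ref{parabolic} and Corollary \ref{two}.

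\section{Moduli of the annuli between Julia components}\label{sec-mod}

Quasisymmetric maps which preserve a fibration tend to be bi-Lipschitz, as shown by Le Donne and Xie \cite{LX}. We obtain a version of this principle from moduli, so that it applies to curves with cusps.

Normalize $f$ so that its simply connected Fatou components contain $0$ and $\infty$, and use the Euclidean metric on $J(f)$. The Julia components are Jordan curves $J_s$, indexed by their itineraries $s\in E_f$ with respect to $A_1,\dots,A_n$ \cite{QYY16}. Their diameters are bounded below. For $s\ne t$, let $A(s,t)$ be the annulus between $J_s$ and $J_t$, and let $w$ be the longest common prefix of $s$ and $t$. Then $f^{\circ|w|}$ maps $A(s,t)$ as a covering of degree $d_w$ onto an essential subannulus of $A$. This subannulus contains one of the $n-1$ annuli between the $A_i$. Hence
\begin{equation}\label{modulus}
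\Mod A(s,t)\asymp 1/d_w,
\end{equation}
with constants depending only on $f$.

A quasisymmetric map $h:J(f)\to J(g)$ induces a bijection $H:E_f\to E_g$ by $h(J_s)=J_{H(s)}$.

\begin{lema}\label{capacity}
There is a constant $c>0$ such that $\Mod A(H(s),H(t))\ge c\Mod A(s,t)$ for all $s\neq t$.
\end{lema}

\begin{proof}
We may assume that $J_s$ lies in the bounded component $\Omega$ of $\C\setminus J_t$. Put $\delta(z)=\dist(z,J_t)$. Let $\varphi$ be a Lipschitz function with compact support in $\Omega$ which equals $1$ on $J_s$. The infimum of $\int|\nabla\varphi|^2$ over such functions is $1/\Mod A(s,t)$. Since $\Omega$ is simply connected, Ancona's Hardy inequality \cite{Anc} gives $\int_\Omega\varphi^2/\delta^2\le16\int_\Omega|\nabla\varphi|^2$.

Fix $c_0\in(0,1/2)$ such that $\eta(c_0)\le1/2$ and every Julia component has diameter greater than $c_0\diam J(f)$. Choose $z_1,\dots,z_N\in J_s$ such that the disks $B_i$ with centers $z_i$ and radii $c_0\delta(z_i)/5$ are disjoint and the disks $5B_i$ cover $J_s$. A circle of radius $r$ about $z_i$ in $B_i$ meets $J_s$. On this circle either $\varphi\ge1/2$, or $\varphi$ oscillates by at least $1/2$. In both cases the integral of $|\nabla\varphi|^2+\varphi^2/\delta^2$ over it is at least a constant times $r/\delta(z_i)^2$. So the integral over $B_i$ is bounded below by a positive constant. Summing over $i$, we get $N\le C/\Mod A(s,t)$.

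Put $\delta_i'=\dist(h(z_i),J_{H(t)})$. By quasisymmetry, $h(J_s\cap5B_i)$ lies within distance $\delta_i'/2$ of $h(z_i)$. Let $\psi_i$ equal $1$ within distance $\delta_i'/2$ of $h(z_i)$, equal $0$ beyond distance $\delta_i'$, and be linear in the distance in between. Then $\max_i\psi_i$ is $1$ on $J_{H(s)}$ and $0$ on $J_{H(t)}$, and its Dirichlet integral is at most $3\pi N$. Hence $1/\Mod A(H(s),H(t))\le3\pi N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}]
Apply Lemma \ref{capacity} to $h$ and $h^{-1}$. By \eqref{modulus}, $H$ is bi-Lipschitz. Conversely, by Theorem \ref{known}(3), the Julia set of a hyperbolic map $f$ is quasisymmetrically equivalent to the product of $E_f$ and a circle.
\end{proof}

\section{Algebraic invariants of the Cantor sets}\label{sec-inv}

\subsection{Rules and characters}
In \S\S\ref{sec-inv}--\ref{sec-non}, $\Gamma$ is a finitely generated subgroup of the multiplicative group $(0,\infty)$. For rational maps we take the group generated by the primes dividing the degrees. We write $[d]$ for the monomial of the Laurent ring $\Z[\Gamma]$ corresponding to $d\in\Gamma$, and put $\ell([d])=\log d$. Monomials are also regarded as lattice points of $\Gamma\otimes\R$. An element of $\N[\Gamma]$ is a sum of monomials, called its \emph{terms} and counted with multiplicity.

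A \emph{rule} is a sum $p=[d_1]+\dots+[d_n]$ with $n\ge2$ and $d_i>1$. The space $E_p$ and its dimension $\alpha>0$ are defined as in the introduction. The cylinder $Z_w\subset E_p$ has \emph{weight} $[w]=[d_w]$. The \emph{polynomial} of a finite disjoint family of cylinders is the sum of their weights. Let $P_p$ be the monoid and $K_p$ the convex cone generated by the terms of $p$. Put
\[
V_p=\{\chi\in\operatorname{Hom}(\Gamma,(0,\infty)):\chi(p)=1\}.
\]
Let $\pi_p$ be the irreducible factor of $1-p$ which vanishes at the point $e^{-\alpha\ell}$ of $V_p$, normalized so that its term with least $\ell$ is $1$. Let $R_p$ be the image of $\Z[P_p]$ in $\Z[\Gamma]/(\pi_p)$.

\begin{lema}\label{hyper}
$(1)$ The polynomial $\pi_p$ vanishes on $V_p$. There is a point of $V_p$ at which only the multiples of $\pi_p$ vanish.

$(2)$ For rules $p$ and $q$, the conditions $V_p=V_q$, $\pi_p=\pi_q$ and $\pi_p\mid 1-q$ are equivalent. They imply $K_p=K_q$.
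\end{lema}

\begin{proof}
Along each curve $s\mapsto\chi e^{-s\ell}$, the value of $p$ decreases from $\infty$ to $0$ with nonzero derivative. So in logarithmic coordinates $V_p$ is an analytic graph over a hyperplane. Hence one irreducible factor of $1-p$ vanishes on all of $V_p$, and the others vanish nowhere on it. For dimension reasons, a polynomial prime to $\pi_p$ vanishes only on a proper analytic subset of $V_p$. Baire's theorem gives (1).

If $\pi_p\mid1-q$, then $V_p\subset V_q$, so the two graphs are equal. By (1), $V_p$ determines $\pi_p$. It also determines the region $\{\chi(p)<1\}$. A linear functional $\lambda$ is nonnegative on $K_p$ if and only if this region is invariant under multiplication by $e^{-t\lambda}$ for all $t>0$.
\end{proof}

Fix $p$, and drop the index from $V$, $K$, $\pi$ and $R$. Let $Q$ be the monoid of monomials which lie in $K$ and whose classes lie in $R$. It is finitely generated, since $\Z[\Gamma\cap K]$ is a finite module over $\Z[P_p]$. Define $I$, $X$, $I_\chi$ and the Cartier type as in the introduction, and put
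\[
\cS=\{\sigma\in\N[Q]:\sigma\equiv1\bmod I\}.
\]
Every $\sigma\in\cS\setminus\{1\}$ is a rule with $V_\sigma=V$ and $K_\sigma=K$. So every element of $Q$ has a power in $P_\sigma$. We call $\sigma$ \emph{generating} if $R_\sigma=R$, that is, if $\Z[Q]=\Z[P_\sigma]+I$.

\begin{lema}\label{boundary}
Let $\sigma\in\cS\setminus\{1\}$, and let $\chi:Q\to[0,\infty)$ be a homomorphism of monoids with $\chi(\sigma)=1$. Then $\chi\in X$, and $\chi$ is positive exactly on $Q\cap F$ for a nonzero face $F$ of $K$. Every monomial of $\Gamma$ which is bounded on $V$ near $\chi$ lies in $K+\R F$. The space $X$ is compact.
\end{lema}

\begin{proof}
The set $\{\chi>0\}$ is a face of the monoid $Q$, so it has the form $Q\cap F$. Extend $\chi|_{Q\cap F}$ to a positive character $\tilde\chi$ of $\Gamma$. Let $\lambda$ be a linear functional which vanishes on $F$ and is positive on $K\setminus F$. Define $s(t)$ by $\chi_t=\tilde\chi e^{-t\lambda-s(t)\ell}\in V$. As $t\to\infty$ we have $s(t)\to0$ and $\chi_t\to\chi$ on $Q$. Hence $\chi$ vanishes on $I$. If $\gamma\notin K+\R F$, we can choose $\lambda$ with $\lambda(\gamma)<0$, and then $\chi_t(\gamma)\to\infty$. Finally, $X$ is closed in $[0,1]^Q$.
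\end{proof}

Write $\bar t$ for the class of $t\in I$ in $I_\chi$. A \emph{derivation at} $\chi$ is an additive map $\partial:\Z[Q]\to\R$ with $\partial(ab)=\chi(a)\partial b+\chi(b)\partial a$. It induces a linear functional on $I_\chi$. The derivation $\partial\gamma=\ell(\gamma)\chi(\gamma)$ shows that
\begin{equation}\label{nonzero}
\overline{1-\sigma}\ne0\quad\text{in }I_\chi,\qquad\text{for all }\sigma\in\cS\setminus\{1\}\text{ and }\chi\in X.
\end{equation}

\subsection{Invariance}
The next lemma is known. It comes from \cite{CP,FM,XR,RRW12}, and we recall the proof.

\begin{lema}\label{linear}
Let $H:E_p\to E_q$ be bi-Lipschitz, and let $v(w)$ be the longest word with $H(Z_w)\subset Z_{v(w)}$. Then $v$ is boundedly finite-to-one, and $v(wi)$ extends $v(w)$ by boundedly many letters. There is a word $w_0$ such that, for the words $w$ extending $w_0$,

$(1)$ the monomials $[v(w)]/[w]$ form a finite set; and

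$(2)$ $H(Z_w)$ is a union of cylinders with polynomial $[w]y_w$, where the $y_w$ form a finite subset of $\N[\Gamma]$.
\end{lema}

\begin{proof}
The diameter of $H(Z_w)$ is comparable to $1/d_w$, and its distance from its complement is at least a constant times $1/d_w$. So $H(Z_w)$ is the copy in $Z_{v(w)}$ of one of finitely many clopen subsets of $E_q$. This gives the first assertions.

The two spaces have the same dimension $\alpha$. Give each the measure for which a cylinder of weight $[d]$ has mass $d^{-\alpha}$. Let $r(w)$ be the ratio of the masses of $H(Z_w)$ and $Z_w$. Then $r$ is bounded, $r(w)$ is a weighted average of the $r(wi)$, and $r(wi)/r(w)$ takes finitely many values. If $r(w_0)$ is close enough to $\sup r$, none of the ratios $r(w_0i)/r(w_0)$ exceeds $1$, so all of them equal $1$. By induction $r$ is constant on the extensions of $w_0$. This gives (1), and (2) follows.
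\end{proof}

\begin{prop}\label{invariance}
If $E_p\sim E_q$, then $\pi_p=\pi_q$ and $R_p=R_q$. Moreover, $\overline{1-p}$ and $\overline{1-q}$ span the same line in $I_\chi$ for every $\chi\in X$.
\end{prop}

\begin{proof}
Replace $H$ by $s\mapsto H(w_0s)$. Now $H$ maps $E_p$ onto a clopen set $U\subset E_q$, and Lemma \ref{linear} holds for all words $w$. For every positive character $\chi$ we get $\sum_w\chi[w]\le C_\chi\sum_v\chi[v]$. So $\chi(q)<1$ implies $\chi(p)<1$. By symmetry $V_p=V_q$, and hence $\pi_p=\pi_q$.

Evaluate at a point $\chi_1$ as in Lemma \ref{hyper}(1), so that $\Z[\Gamma]/(\pi)$ becomes a subring of $\R$. Give $E_q$ the measure for which $Z_v$ has mass $\chi_1[v]$. Then $\chi_1(y_w)=\sum_i\chi_1[d_i]\chi_1(y_{wi})$. Passing to a cylinder at which $\chi_1(y_w)$ is largest, we may assume that all the $y_w$ have the same class $c\neq0$ modulo $\pi$. The masses of the clopen subsets of $U$ then generate the additive group $cR_p$. This group is also generated by the masses of the cylinders in $U$, so it is stable under multiplication by $R_q$. Hence $R_q\subset R_p$, and equality follows by symmetry. We have also shown that every term of every $y_w$ lies in $cR$.

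Now fix $\chi\in X$, with face $F$. Let $R_F$ be obtained from $R$ by inverting the monomials of $P_p\cap F$. Write $y_\emptyset=\sum\gamma_i$. The elements $a_i=\gamma_i/c$ of $R$ have sum $1$, so we may assume that $\chi(a_1)>0$. For a monomial $\gamma\in cR$, the quotient $\gamma/\gamma_1=(\gamma/c)/a_1$ is bounded on $V$ near $\chi$. By Lemma \ref{boundary} it lies in $K+\R F$, so it is integral over $R_F$. In particular $1/a_1=\sum\gamma_i/\gamma_1$ is integral over $R_F$. Since $a_1\in R_F$, this implies $1/a_1\in R_F$. Therefore $\gamma/\gamma_1\in R_F$ for all these $\gamma$. It follows that there is $\mu\in P_p\cap F$ such that all the polynomials $\tilde y_w=\mu y_w/\gamma_1$ lie in $\N[Q]$. They are congruent to each other modulo $I$, and $\chi(\tilde y_\emptyset)=\chi(\mu)/\chi(a_1)>0$.

Two partitions of $U$ into cylinders have a common subdivision. Hence $\tilde y_\emptyset-\sum_{|w|=N}[w]\tilde y_w$ lies in $(1-q)\Z[Q]$, that is,
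\[
(1-p^N)\,\tilde y_\emptyset\equiv\sum_{|w|=N}[w]\,(\tilde y_w-\tilde y_\emptyset)\pmod{1-q}.
\]
Pass to the quotient of $I_\chi$ by the line of $\overline{1-q}$. The left side becomes $N\chi(\tilde y_\emptyset)\,\overline{1-p}$. The right side becomes a convex combination of a fixed finite set of vectors. Letting $N\to\infty$, we see that $\overline{1-p}$ vanishes in the quotient. By \eqref{nonzero} the two lines are equal.
\end{proof}

\section{Bi-Lipschitz maps for the Cartier type}\label{sec-cartier}

The plan is to compare every generating rule $q$ with one well chosen rule $\rho$. We match clopen subsets of $E_q$ and $E_\rho$ whose polynomials are congruent modulo $I$, subdivide them, and match again. The resulting map is bi-Lipschitz if only finitely many shapes occur. The main point is Proposition \ref{bounded}: after a deep subdivision the discrepancy between the two sides can be shared out in bounded portions, with a bound independent of the initial shapes. The use of positive polynomials in such matching problems goes back to \cite{Han,MT}.

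\subsection{Cuts and positivity}
This subsection does not assume the Cartier type. We use formal series in $\Z[[Q]]$, ordered coefficientwise. We write $|\Phi|$ for the series of absolute values, and $\Phi_{<L}$, $\Phi_{\ge L}$ for the truncations with respect to $\ell$. If $\sigma\in\N[Q]$ has no constant term, put $G_\sigma=(1-\sigma)^{-1}\ge1$. For $\sigma\in\cS\setminus\{1\}$, the \emph{cut} of $e\in\Z[Q]$ at level $L$ is
\[
C^\sigma_L(e)=e-(1-\sigma)(eG_\sigma)_{<L}=(1-\sigma)(eG_\sigma)_{\ge L}.
\]
It is obtained by repeatedly replacing each monomial $\gamma$ with $\ell(\gamma)<L$ by $\gamma\sigma$, which corresponds to subdividing cylinders. The cut is linear in $e$, and $0\le C^\sigma_L(e)\le eG_\sigma$ if $e\ge0$. For large $L$ it is supported in $L\le\ell<L+D$, where $D$ depends only on $\sigma$. Polynomials congruent modulo $1-\sigma$ have the same cuts for all large $L$.

\begin{lema}\label{polya}
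If $a\in\Z[P_\sigma]$ is positive on $X$, then $C^\sigma_L(a)\ge0$ for all large $L$.
\end{lema}

\begin{proof}
Map $\Z[t_1,\dots,t_m]$ onto $\Z[P_\sigma]$ by sending the variables to the terms of $\sigma$. Let $b_1,\dots,b_r$ generate the kernel, and let $\tilde a$ be a preimage of $a$. A common zero of the $b_j$ in the standard simplex is a homomorphism $P_\sigma\to[0,1]$. It extends to $Q$ by taking roots, and so it gives a point of $X$ by Lemma \ref{boundary}. Hence $\tilde a+k\sum b_j^2$ is positive on the simplex for a large integer $k$. Make it homogeneous using $\sum t_i$. P\'olya's theorem \cite[\S2.24]{HLP} says that a form which is positive on the simplex has nonnegative coefficients after multiplication by a high power of $\sum t_i$. So $a$ is congruent modulo $1-\sigma$ to an element of $\N[P_\sigma]$.
\end{proof}

By a \emph{ray} we mean a one-dimensional face of $K$. Each term of $\sigma$ has a power which is a product of powers of any given nonconstant monomials on the rays. Therefore:
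\begin{equation}\label{unit}
\parbox{0.85\textwidth}{If $M\subset Q$ meets every ray, then for large $N$ each term of $\sigma^N$ lies in $MQ$, and in $MP_\sigma$ if $M\subset P_\sigma$. In particular, $M$ and $1-\sigma$ generate the unit ideal.}
\end{equation}

For a ray $F$, let $x_F$ be the generator with $\ell(x_F)>0$ of the group generated by $Q\cap F$. There is one point $\chi_F\in X$ with face $F$. It equals $e^{-s\ell}$ on $F$ for some $s\ge0$. We call $F$ and $\chi_F$ \emph{special} if $s=0$. In this case each $\sigma\in\cS$ has exactly one term on $F$, which we denote by $\sigma_F$.

Let $\phi_N^\sigma$ be the sum of the $N$-th powers of the terms of $\sigma$. On $X$ we have $0<\phi^\sigma_N\le1$, and $\phi^\sigma_N$ decreases to $0$ except at the special points. By compactness:
\begin{equation}\label{dini}
\parbox{0.85\textwidth}{If $b\ge0$ is continuous on $X$, $c>0$, and $b<c$ at the special points, then $b\,\phi^\sigma_N<c$ on $X$ for large $N$.}
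\end{equation}

\begin{lema}\label{seed}
Let $q$ be generating. Let $\gamma_1,\dots,\gamma_r\in Q\setminus\{1\}$ be such that each ray contains at least one of them and each special ray contains exactly one. Then there are $a_1,\dots,a_r\in\N[P_q]$, positive on $X$ and all having the same monomials, such that $\sum\gamma_ia_i\in\cS$.
\end{lema}

\begin{proof}
The sum $b=\sum\gamma_i$ is positive on $X$ and equals $1$ at the special points. By \eqref{dini}, there is $N$ with $|1-b\phi^q_N|<1$ on $X$. Choose $c\in\Z[P_q]$ congruent to $1-b\phi_N^q$ modulo $I$. By \eqref{unit}, choose $b_i\in\Z[P_q]$ with $\sum\gamma_ib_i\equiv1\bmod I$. Put
\[
a_i=\phi^q_N\,(1+c+\dots+c^{k-1})+c^kb_i.
\]
Then $\sum\gamma_ia_i\equiv1\bmod I$, and $a_i\to1/b$ uniformly on $X$ as $k\to\infty$. Fix $k$ and an integer $m$ with $1/m<a_i<m$ on $X$. By Lemma \ref{polya}, $C^q_L(1)\le mC_L^q(a_i)\le m^2C_L^q(1)$ for large $L$. Replace each $a_i$ by this cut.
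\end{proof}

The rule $p^N$ is generating, since $\gamma\equiv\gamma p^{N-1}\bmod I$ for each term $\gamma$ of $p$. Applying Lemma \ref{seed} to it, we obtain:
\begin{equation}\label{shift}
\parbox{0.85\textwidth}{Given $N\ge1$ and an integer $b_F$ for each special ray $F$, there is $\sigma\in\cS$ with $\sigma_F\in x_F^{\,b_F+N\Z}$ for all special $F$.}
\end{equation}

\subsection{Partitions with prescribed weights}
For the rest of this section, $p$ is of Cartier type. By \eqref{nonzero}, $\overline{1-\sigma}$ spans $I_\chi$ for every $\sigma\in\cS\setminus\{1\}$ and $\chi\in X$.

For a ray $F$, the image of $Q$ in $\Gamma/x_F^{\Z}$ is a finitely generated monoid without nontrivial units. So it is generated by its irreducible elements. We regard these as cosets of $x_F^\Z$ and call them the \emph{irreducible $F$-classes}.

\begin{lema}\label{classes}
Let $\sigma\in\cS\setminus\{1\}$. Every irreducible $F$-class contains a term of $\sigma$. If $F$ is special and $\sigma_F=x_F^b$, then it contains at least $b$ terms.
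\end{lema}

\begin{proof}
Let $\chi_F=e^{-s\ell}$ on $F$. Put $\partial\gamma=e^{-s\ell(\gamma)}$ for $\gamma$ in the given class, and $\partial\gamma=0$ for the other monomials. By irreducibility, $\partial$ is a derivation at $\chi_F$. Suppose that $\partial\sigma=0$. Then $\partial$ vanishes on $I$, so $\partial p=0$ and the class contains no term of $p$. By irreducibility it contains no element of $P_p$. Then $\partial$ vanishes on $\Z[P_p]+I=\Z[Q]$, which is absurd.

If $F$ is special, $\partial\sigma$ is the number of terms in the class. The derivation $\partial'\gamma=\chi_F(\gamma)\ell(\gamma)/\ell(x_F)$ has $\partial'\sigma=b$. Since $I_{\chi_F}$ is a line, $\partial\sigma=\kappa b$ for a positive rational number $\kappa$ independent of $\sigma$. By \eqref{shift}, $b$ can be made prime to the denominator of $\kappa$. So $\kappa$ is an integer.
\end{proof}

\begin{lema}\label{realize}
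Let $q$ be generating, and let $\sigma\in\cS$ have terms $\theta_i$. Then $E_q$ can be partitioned into finite unions of cylinders with polynomials $\theta_iz_i$, where $z_i\in\cS$.
\end{lema}

\begin{proof}
Let $\theta\in Q$. By Lemma \ref{classes}, $\theta\in P_q\,x_F^\Z$ for each ray $F$. So there is $\gamma_F\in Q\cap F$, $\gamma_F\neq1$, with $\theta\gamma_F\in P_q$. Lemma \ref{seed} gives $z\in\cS$ with $\theta z\in\N[P_q]$.

Do this for each $\theta_i$, and let $\mu_j$ be the terms of all the products $\theta_iz$ so obtained. Then $t=1-\sum\mu_j$ lies in $I\cap\Z[P_q]$, and the $\mu_j$ meet every ray. By \eqref{unit} there are $b_j\in\Z[P_q]$ with $\sum\mu_jb_j\equiv1\pmod{1-q}$. Hence
\begin{equation}\label{absorb}
\sum\mu_j(1+b_jt)\equiv1\pmod{1-q}.
\end{equation}
Each $1+b_jt$ equals $1$ on $X$. By Lemma \ref{polya}, for large $L$ the cut of $\mu_j(1+b_jt)$ lies in $\mu_j\cS$. By \eqref{absorb} these cuts add up to $C^q_L(1)$, which is the polynomial of a partition of $E_q$ into cylinders. Group these cylinders according to the index $i$.
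\end{proof}

\subsection{A well mixed rule}
Let $\fn$ be the ideal of $\Z[Q]$ spanned by the nonconstant monomials which lie on no special ray.

\begin{lema}\label{mixed}
There is $\rho\in\cS\setminus\{1\}$ such that $\fn\subset\Z[P_\rho]+(1-\rho)$.
\end{lema}

\begin{proof}
Apply Lemma \ref{seed} with one monomial on each special ray, and two consecutive powers of $x_F$ on each other ray $F$. Let $\rho_1$ be the square of the resulting rule. On each non-special ray $F$, it has two terms with quotient $x_F$.

Let $F$ be special, with $(\rho_1)_F=x_F^b$. An irreducible $F$-class consists of $b$ cosets of $x_F^{b\Z}$, and it contains at least $b$ terms of $\rho_1$ by Lemma \ref{classes}. Each of these terms is the product of a nonconstant monomial on $F$ and a monomial outside $F$, so it lies on no ray. Replace each term $\gamma$ of $\rho_1$ which lies on no ray by $\gamma\sigma^\gamma$, with $\sigma^\gamma\in\cS$. By \eqref{shift}, we can do this so that, for all special $F$ at once, the monomials $\gamma(\sigma^\gamma)_F$ meet all $b$ cosets of each irreducible $F$-class. Call the result $\rho$. Its terms on the rays are those of $\rho_1$.

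Let $\nu\in\fn$ be a monomial and $F$ a ray. We claim that $\nu\mu_F\in P_\rho$ for some $\mu_F\in P_\rho\cap F$. If $F$ is not special, then $\nu\in P_\rho x_F^\Z$ by Lemma \ref{classes}, and $P_\rho$ contains all large powers of $x_F$. If $F$ is special, the class of $\nu$ is a nonempty product of irreducible classes, so $\nu\in P_\rho\rho_F^\Z$ by construction. This proves the claim. By \eqref{unit}, $\nu\rho^N\in\N[P_\rho]$ for large $N$.
\end{proof}

Fix this rule $\rho$ and write $G=G_\rho$. From now on, $\equiv$ denotes congruence modulo $1-\rho$. Modulo $\fn+(1-\rho)$, the monomials $\rho_F$ are orthogonal idempotents with sum $1$. This gives a surjection
\[
\spe:\Z[Q]\to\prod_{F\text{ special}}\Z[\Lambda_F],\qquad\Lambda_F=x_F^\Z/\rho_F^\Z,
\]
with kernel $\fn+(1-\rho)$. Its $F$-component adds up the coefficients on $F$, coset by coset. (An empty product is the zero ring.) By \eqref{shift}, $\spe(\cS)=\prod\Lambda_F$. Hence the group $\Z[Q]/(\fn+I)$ is spanned by the $\rho_F$. By Lemma \ref{mixed}, $\rho$ is generating.

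\begin{lema}\label{positive}
If $e\in\Z[Q]$ is positive on $X$ and $\spe(e)$ has nonnegative coefficients, then $C^\rho_L(e)\ge0$ for all large $L$.
\end{lema}

\begin{proof}
By Lemma \ref{polya}, there is $z\in\N[P_\rho]$ without constant term such that $e-z\in I$. It has $\chi_F(e)$ terms on each special ray $F$. Multiply these terms by suitable elements of $\cS$, using \eqref{shift}. We obtain $z=\sum\mu_j\in\N[Q]$ with $e-z\in I$ and $\spe(z)=\spe(e)$. So $e\equiv z+t$ with $t\in I\cap\fn$. The $\mu_j$ meet every ray, so $\sum\mu_jb_j\equiv1$ for some $b_j\in\Z[Q]$. Then $e\equiv\sum\mu_j(1+b_jt)$. Since $b_jt\in I\cap\fn$, Lemmas \ref{mixed} and \ref{polya} apply to each $1+b_jt$.
\end{proof}

By Nakayama's lemma, for each $\chi\in X$ the module $I/(1-\rho)$ is annihilated by a polynomial which does not vanish at $\chi$. Taking a finite sum of squares, we find $u_0\in\Z[Q]$ with
\begin{equation}\label{annihilator}
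u_0>0\text{ on }X\qquad\text{and}\qquad u_0I\subset(1-\rho).
\end{equation}
Since $\spe(u_0)\spe(1-\sigma)=0$ for all $\sigma\in\cS$, each component of $\spe(u_0)$ has equal coefficients, and these are positive. By Lemma \ref{positive} we may assume that $u_0\in\N[Q]$. It has a term on every ray.

Put $\fk=\fn I+(1-\rho)$.

\begin{lema}\label{finite}
The set $\cS$ is finite modulo $\fk$. For each $q\in\cS$ there is $N\ge1$ with $1-q^N\in\fk$.
\end{lema}

\begin{proof}
The finitely generated module $(I\cap\ker\spe)/\fk$ is annihilated by $\fn$, $I$ and $u_0$. The ring $\Z[Q]/(\fn,I,u_0)$ is a quotient of $\prod\Z/\chi_F(u_0)\Z$. So this module is finite. As $\spe(\cS)$ is finite, the first assertion follows. Hence $q^{m}(1-q^N)\in\fk$ for some $m,N\ge1$. Finally, $I/\fk$ is a module over $\prod\Z[\Lambda_F]$, in which $\spe(q)$ is a unit.
\end{proof}

\begin{lema}\label{green}
$(1)$ For each $q\in\cS\setminus\{1\}$ there is $\omega\in\N[Q]$ with $G_q\le\omega G$.

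$(2)$ There is $\omega_1\in\N[Q]$ such that, for all $y,z\in\cS$, the inequality $yG\le\omega_1zG$ holds at all but finitely many monomials.
\end{lema}

\begin{proof}
(1) Write $u_0(1-q)=v(1-\rho)$, and let $D$ exceed the values of $\ell$ on the monomials of $v$. Then
\[
u_0G-u_0C^q_L(1)\,G=v\,(G_q)_{<L}
\]
is supported in $\ell<L+D$. On each ray choose a monomial $\mu$ of $u_0G$ with $\ell(\mu)\ge D$. The polynomial $\mu C^q_L(1)$ is at most $u_0C_L^q(1)G$ and is supported in $\ell\ge L+D$. So $\mu C_L^q(1)\le u_0G$. For $L=\ell(\gamma)$, the coefficients of $\gamma$ in $C^q_L(1)$ and $G_q$ agree. Hence $\mu G_q\le u_0G$. Now use \eqref{unit} and $G_q=1+\dots+q^{N-1}+q^NG_q$.

(2) By \eqref{unit}, $\sum\mu_jb_j\equiv1$, where the $\mu_j$ are the terms of $u_0$. So $yG\le(\sum|b_j|)\,u_0yG$ apart from finitely many monomials. By \eqref{annihilator}, $u_0yG-u_0zG$ is a polynomial.
\end{proof}

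The next lemma splits a cut of $1$ into two parts. A discrepancy in $I$ disappears on the first part and passes unchanged to the second.

\begin{lema}\label{reset}
There are $u,\eps\in\N[P_\rho]$ without constant terms such that

$(1)$ $u+\eps\equiv1$, and $\eps t\equiv t$ for all $t\in I$;

$(2)$ $\fn\subset\fu+(1-\rho)$, where $\fu$ is the ideal of $\Z[Q]$ generated by the terms of $u$; and

$(3)$ $u\,G_\eps\,G\le G$.
\end{lema}

\begin{proof}
Let $\nu$ be the sum of a finite set of monomials generating $\fn$. It vanishes at the special points. By \eqref{dini}, $u_1=u_0\phi^\rho_N\nu$ is less than $1$ on $X$ for some $N$. For large $L$ put $u=C^\rho_L(u_1)$ and $\eps=C_L^\rho(1-u_1)$. These lie in $\N[P_\rho]$ by Lemmas \ref{mixed} and \ref{polya}, and (1) follows from \eqref{annihilator}. Every term of $u_1$ lies in $\fu+(1-\rho)$, and the terms of $u_0\phi_N^\rho$ meet every ray. So \eqref{unit} gives (2). Finally, $\rho'=u+\eps$ satisfies $1-\rho'=(1-\rho)b$ with $b=G_{<L}$. Thus $G=bG_{\rho'}$, and
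\[
uG_\eps G=b\,(G_{\rho'}-G_\eps)\le bG_{\rho'}=G.\qedhere
\]
\end{proof}

\subsection{Matching the cuts}

\begin{prop}\label{bounded}
Let $q\in\cS\setminus\{1\}$ with $1-q\in\fk$. There are a finite set $T\subset I$ and $D_0>0$ with the following property. For all $y,z\in\cS$ and all sufficiently large $L$,
\begin{equation}\label{share}
C^q_L(y)=\sum_j\delta_j(1+t_j)\qquad\text{with }t_j\in T,
\end{equation}
where the $\delta_j$ are the terms of $C^\rho_{L-D_0}(z)$.
\end{prop}

\begin{proof}
Choose generators $\tau_0=1-\rho,\tau_1,\dots,\tau_r$ of $I$. By Lemma \ref{finite}, we may assume that every difference of two elements of $\cS$ is congruent to some $\tau_i$ modulo $\fk$. Below, $\omega\in\N[Q]$ and $D>0$ may change from line to line, but they never depend on $y$, $z$ or $L$. How large $L$ must be may depend on $y$ and $z$. Call a polynomial $a$ \emph{tame} if it is supported in $L\le\ell<L+D$ and $|a|\le\omega G$.

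\emph{Step 1.} By Lemma \ref{reset}(2), $1-q\equiv\sum h_i\tau_i$ with $h_i\in\fu$, so $|h_i|\le\omega u$. Put $\Phi_i=h_iG_qG_\eps$. By Lemmas \ref{green}(1) and \ref{reset}(3), $|\Phi_i|\le\omega G$. Since $h_iG_q=(1-\eps)\Phi_i$, we can define
\[
a_i=h_i(G_q)_{<L}-(1-\eps)(\Phi_i)_{<L}=(1-\eps)(\Phi_i)_{\ge L}-h_i(G_q)_{\ge L}.
\]
The two expressions show that $a_i$ is tame. As $(1-\eps)\tau_i\equiv0$,
\[
1-C^q_L(1)=(1-q)(G_q)_{<L}\equiv\sum a_i\tau_i.
\]
For each term $\theta$ of $y$, take this congruence at level $L-\ell(\theta)$ and multiply it by $\theta$. The sum expresses $y-C^q_L(y)$, modulo $1-\rho$, as a combination of the $\tau_i$ with coefficients bounded by $\omega yG$. They are tame by Lemma \ref{green}(2).

\emph{Step 2.} Write $y-z\equiv\tau_{i_0}+\sum b_i\tau_i$ with $b_i\in\fn$. On $X$ we have $0\le\eps\le1$, and $\fn$ vanishes wherever $\eps=1$, by Lemma \ref{reset}. So there is $k$ such that every $\eps^kb_i$ takes values in $(-1,1)$ on $X$. By Lemmas \ref{mixed} and \ref{polya}, $|C^\rho_L(\eps^kb_i)|\le C_L^\rho(1)\le G$ for large $L$. Thus
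\[
y-z\equiv C^\rho_L(1)\,\tau_{i_0}+\sum C^\rho_L(\eps^kb_i)\,\tau_i
\]
also has tame coefficients.

\emph{Step 3.} By the first two steps,
\[
C^q_L(y)-C^\rho_L(z)=\sum_{i=0}^ra_i\tau_i,
\]
where $a_1,\dots,a_r$ are tame. The two cuts are tame by Lemma \ref{green}. So $(1-\rho)a_0$ is tame. Looking at the lowest and highest monomials, we see that $a_0$ is also supported in $L\le\ell<L+D$. Hence $|a_0|\le|(1-\rho)a_0|\,G_{<D}$, and $a_0$ is tame.

\emph{Step 4.} By Lemma \ref{green}(2), $|a_i|\le\omega zG$ for all $i$. Let $D_0$ exceed the values of $\ell$ on the monomials of this $\omega$, and put $z'=C^\rho_{L-D_0}(z)$. Then $(zG)_{\ge L-D_0}=z'G$. In view of the supports, $|a_i|\le\omega\,G_{<D+D_0}\,z'$. Also $z'-C^\rho_L(z)=\tau_0\,(z'G)_{<L}$, and $(z'G)_{<L}\le G_{<D_0}z'$. Therefore
\[
C_L^q(y)=z'+\sum a_i'\tau_i\qquad\text{with }|a_i'|\le\omega z'.
\]
Since $z'=\sum\delta_j$, we can write $a_i'=\sum_j\delta_ja_{ij}$ with $a_{ij}\in\Z[Q]$ and $|a_{ij}|\le\omega$. The elements $t_j=\sum_ia_{ij}\tau_i$ lie in a fixed finite set.
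\end{proof}

\begin{thm}\label{sufficient}
Let $p$ be of Cartier type. If $\pi_q=\pi_p$ and $R_q=R_p$, then $E_q\sim E_p$.
\end{thm}

\begin{proof}
The hypothesis says that $q$ is a generating element of $\cS$. It suffices to prove $E_q\sim E_\rho$ for every such $q$. The rule $q^N$ is generating and $E_{q^N}\sim E_q$. So by Lemma \ref{finite} we may assume that $1-q\in\fk$.

We first remove the signs from \eqref{share}. For each special $F$, choose in every coset of $x_F^\Z$ in $\Gamma$ one coset of $\rho_F^\Z$, and call it preferred. By \eqref{shift}, for each $\gamma\in Q$ we can choose $\sigma^\gamma$ from a fixed finite subset of $\cS$ so that $\gamma(\sigma^\gamma)_F$ lies in a preferred coset for every special $F$. Let $\mathcal T$ be the linear map with $\mathcal T\gamma=\gamma\sigma^\gamma$.

For $\delta\in Q$ and $t\in T$, the polynomial $e=\delta^{-1}\mathcal T(\delta(1+t))$ lies in a fixed finite subset of $1+I$. Its monomials on a special ray $F$ lie in a single coset of $\rho_F^\Z$, and their coefficients have sum $\chi_F(e)=1$. By Lemma \ref{positive}, there is $D_1$ such that the cuts of all these $e$ at all levels at least $D_1$ are nonnegative.

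Let $\gamma_i$ be the terms of $C^q_L(y)$. All the $\gamma_i$ and $\delta_j$ satisfy $|\ell-L|\le D_2$ for a constant $D_2$. Apply the linear map $C^\rho_{L+D_1+D_2}\circ\mathcal T$ to \eqref{share}. We obtain
\begin{equation}\label{common}
\sum_i\gamma_i\sigma_i'=\sum_j\delta_j\sigma_j,
\end{equation}
where the $\sigma_i'$ and $\sigma_j$ are nonnegative. They are cuts of finitely many polynomials at levels in a bounded range. So they lie in a finite set $\Sigma\subset\cS$ which is independent of $y$, $z$ and $L$.

For each $\sigma\in\Sigma$, fix partitions of $E_q$ and of $E_\rho$ as in Lemma \ref{realize}. Let $Y\subset\cS$ be the finite set consisting of $1$ and all the $z_i$ which occur. For each pair $(y,z)\in Y^2$, fix $L>D_0$ for which \eqref{common} holds.

A \emph{matched pair of weight} $\theta$ consists of finite unions of cylinders $U\subset E_q$ and $U'\subset E_\rho$ with polynomials $\theta y$ and $\theta z$, where $y,z\in Y$. We start from the pair $(E_q,E_\rho)$, of weight $1$. Given a matched pair, cut $U$ into cylinders of weights $\theta\gamma_i$ and $U'$ into cylinders of weights $\theta\delta_j$. Divide each of these cylinders by a copy of the partition fixed for $\sigma_i'$ or $\sigma_j$. By \eqref{common}, the pieces of $U$ and of $U'$ can be arranged in matched pairs.

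Iterating, we get nested partitions of $E_q$ and $E_\rho$ which correspond to each other. In each step, $\ell$ of the weight increases by an amount between two positive constants. A piece of weight $[d]$ lies in one cylinder of weight comparable to $[d]$, and it is a union of such cylinders. So its diameter is at most $C/d$, and its distance from its complement is at least $1/(Cd)$. Hence the partitions define a bijection $E_q\to E_\rho$. If two points are separated for the first time inside a piece of weight $[d]$, then their distance and the distance of their images are both comparable to $1/d$. So the bijection is bi-Lipschitz.
\end{proof}

\section{Infinitely many classes with the same ring}\label{sec-non}

\begin{thm}\label{infinite}
If $p$ is not of Cartier type, there are generating rules $q_0,q_1,\ldots\in\cS$ such that the spaces $E_{q_k}$ are pairwise not bi-Lipschitz equivalent.
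\end{thm}

\begin{proof}
Choose $\chi\in X$ with $\dim I_\chi\ge2$. Let $W\subset I_\chi$ be spanned by the vectors $\overline{1-\sigma}$, $\sigma\in\cS$. We claim that $W=I_\chi$.

If $t\in I\cap\Z[P_p]$, then $1-t$ is congruent modulo $1-p$ to an element of $\cS$, by Lemma \ref{polya}. So $\bar t\in W$. Next let $\theta\in Q\setminus\{1\}$, and choose $\tilde\theta\in\Z[P_p]$ with $\tilde\theta-\theta\in I$. Apply Lemma \ref{seed} to $p$, with $\gamma_1=\theta$ and the other $\gamma_i$ in $P_p$. For the resulting $\sigma=\sum\gamma_ia_i$ we have
\[
1-\sigma=t+a_1(\tilde\theta-\theta)\qquad\text{with }t\in I\cap\Z[P_p].
\]
Since $\chi(a_1)>0$, the class of $\tilde\theta-\theta$ lies in $W$. Elements of these two kinds generate $I$, which proves the claim.

So there is $\sigma\in\cS$ such that $\overline{1-\sigma}$ and $\overline{1-p}$ are linearly independent. Choose a term $\gamma$ of $p$ with $\chi(\gamma)>0$, and put
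\[
q_k=p-\gamma+\gamma\sigma^k.
\]
Then $q_k\in\cS$. It is generating, because $\gamma\sigma^k-\gamma\in I$. In $I_\chi$,
\[
\overline{1-q_k}=\overline{1-p}+k\,\chi(\gamma)\,\overline{1-\sigma}.
\]
These vectors span different lines. Now apply Proposition \ref{invariance}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{selfsimilar} and \ref{main}]
Theorem \ref{selfsimilar} is the union of Proposition \ref{invariance} and Theorems \ref{sufficient} and \ref{infinite}. Together with Theorem \ref{reduction}, it gives parts (1) and (2) of Theorem \ref{main}. For part (3), let $p=p_f$. If $[d]$ is a term of $q_k$, then $d>1$ is rational and has a power which is an integer. So $d$ is an integer. The rule $q_k$ has the same dimension $\alpha<1$ as $p$, so the sum of the $1/d$ is less than $1$. By Theorem \ref{known}(1), $q_k$ comes from a hyperbolic Cantor circle map.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criteria}]
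By \eqref{nonzero}, it is enough to show that $I$ is principal.

(1) Suppose that $\pi h\in\Z[Q]$ with $h\in\Z[\Gamma]$. If $h$ had monomials outside $Q$, the one with least $\ell$ would survive in $\pi h$. Hence $I=\pi\Z[Q]$.

(2) Here $K$ is a ray $F$, and $Q$ contains all large powers of $x_F$. Then $x_F$ is congruent modulo $\pi$ to $x_Fp^N$, which lies in $\Z[Q]$ for large $N$. So $x_F\in Q$ and $\Z[Q]=\Z[x_F]$. The ideal $I$ is prime and contains no nonzero integer, so it is principal by Gauss's lemma.

(3) By (2) we may assume that the degrees are not all equal. Then $1-p=(1-p_0)-c\,x_r^k$, where $c$ is an integer multiple of a monomial, $p_0\ne0$, and neither involves $x_r$. The polynomial $1-p_0$ has a zero with nonzero gradient, so it has a simple irreducible factor. It is prime to $c$. By Eisenstein's criterion $1-p$ is irreducible, and (1) applies.

For the degrees $(3,6,6,12,16)$, write $x=x_2$ and $y=x_3$. Then
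\[
p=x^4+y(1+x)^2,\qquad1-p=(1+x)\,\pi,\qquad\pi=(1-x)(1+x^2)-y(1+x).
\]
All monomials of $y\pi$ other than $x^3y$ lie in $P_p$, so $x^3y\in Q$. The zeros $(1,0)$ and $(\sqrt{-1},0)$ of $\pi$ define the same homomorphism on $R$. Hence $x^j\in Q$ only if $4\mid j$, and $x_F=x^4$ for the ray $F$ of $x$. The $F$-class of $x^3y$ is irreducible and contains no term of $p$. By Lemma \ref{classes}, $p$ is not of Cartier type.
\end{proof}

\section{Parabolic maps and maps with two annuli}\label{sec-para}

The boundary of a parabolic periodic Fatou component of $f$ has itinerary $aaa\cdots$, where $a$ is a word of length one or two. We call $a$ a \emph{parabolic word}. The number $d_a$ is the corresponding parabolic degree. By \cite[Theorem 1.6]{QYY16}, a Julia component is a quasicircle if and only if the closure of its forward orbit avoids the boundaries of the parabolic periodic components. Equivalently, $J_s$ fails to be a quasicircle if and only if $s$ contains arbitrarily long repetitions of a parabolic word.

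\begin{proof}[Proof of Theorem \ref{parabolic}]
Let $H:E_f\to E_g$ be the bi-Lipschitz map induced by a quasisymmetric map, and let $w_0$ be given by Lemma \ref{linear}. Let $a$ be a parabolic word of $f$, and put $s=w_0aaa\cdots$. Then $J_s$ is not a quasicircle, so neither is $J_{H(s)}$. Hence $H(s)$ contains arbitrarily long repetitions of a parabolic word $b$ of $g$.

The words $v(w_0a^j)$ are prefixes of $H(s)$, and their lengths tend to infinity with bounded gaps. By Lemma \ref{linear}(1), the weights of all the prefixes of $H(s)$ therefore lie in finitely many cosets of $[a]^\Z$. In a long repetition of $b$, two prefixes which differ by a power of $b$ have weights in the same coset. So a positive power of $[b]$ is a power of $[a]$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{two}]
Rao, Ruan and Wang \cite{RRW12} proved that two dust-like self-similar sets, each generated by two maps, are bi-Lipschitz equivalent if and only if their pairs of ratios agree or are $\{\lambda,\lambda^5\}$ and $\{\lambda^2,\lambda^3\}$ for some $\lambda\in(0,1)$. A McMullen map with Cantor circle Julia set is hyperbolic, with degrees $k$ and $l$. So (1) follows from Theorem \ref{reduction}.

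For (2), suppose that the Julia sets are equivalent. By the same two results, $f$ and $g$ have the same unordered degrees. For $n=2$ there is only one parabolic type, and its parabolic degree is one of the two degrees. Since these are multiplicatively independent, Theorem \ref{parabolic} shows that the parabolic degrees of $f$ and $g$ are equal. Theorem \ref{known}(2) now gives the conjugacy. The converse holds because quasiconformal maps of the sphere are quasisymmetric.
\end{proof}

\end{document}
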